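# Absence of an upper critical dimension for Kardar-Parisi-Zhang growth at infinite coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kardar-Parisi-Zhang (KPZ) growth on a $d$-dimensional lattice at infinite coupling, where it becomes the zero-temperature directed polymer. For any log-concave noise, including Gaussian and exponential noise, we prove that the roughness and growth exponents are at least $c/d$ in every dimension, with a universal constant $c>0$. This dynamics therefore has no finite upper critical dimension. The proof uses no truncation and no scaling hypothesis.

PACS numbers: 05.40.-a, 05.70.Ln, 68.35.Ct

Many surfaces that grow by local random rules become rough in the same way. Their common large-scale description is the KPZ equation [1,2],

$$\partial_t h=\nu\nabla^2h+\frac{\lambda}{2}(\nabla h)^2+\eta ,\tag{1}$$

for a height $h(x,t)$ above a $d$-dimensional substrate, driven by white noise $\eta$. The height can also be read as the free energy of a directed polymer in a random medium.

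On a periodic substrate of side $L$ the roughness is measured by

$$W^2(L,t)=\mathbb E\,\frac1{L^d}\sum_x\,[h(x,t)-\bar h(t)]^2 ,\tag{2}$$

where $\bar h$ is the spatial mean and $\mathbb E$ is the noise average. The growth exponent $\beta$ and the roughness exponent $\alpha$ are defined by $W\sim t^\beta$ before saturation and $W\sim L^\alpha$ after it.

On a tree, which represents $d=\infty$, the fluctuations stay bounded even at strong coupling [3]. It is a long-standing question whether $\alpha$ already vanishes above a finite dimension $d_c$. Field-theoretic and mode-coupling arguments give $d_c\le4$ [4], while simulations up to $d=15$ find $\alpha>0$ [5]. Castellano, Gabrielli, Marsili, Muñoz and Pietronero [6] analyzed the real-space renormalization scheme of Ref. [7] and concluded that $\alpha$ is at least of order $1/d$. Their calculation projects the dynamics on one parameter, keeps two surface layers, and distributes the occupied sites at random. The recent bound $\alpha\ge1/(d+1)$ of Lapas, Gomes-Filho and Oliveira [8] rests on a scaling hypothesis for an effective noise.

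Much less has been proved. For $d=1$ there are exactly solved models [9], and for general noise there are logarithmic lower bounds on the variance, as well as power laws for shape fluctuations [10]. In higher dimensions, work on the related first-passage models shows that the nonrandom correction to the passage time diverges [11] and gives power-law *upper* bounds under rotation invariance [12]. To our knowledge, even the divergence of the variance has not been established for $d\ge2$. Its first-passage version is listed as an open problem in Ref. [13], and the recent review [8] notes that rigorous results do not exclude a finite $d_c$.

In this Letter we prove the $1/d$ lower bound directly for the microscopic dynamics

$$h(x,t+1)=\max_{e\in\mathcal S}h(x+e,t)+\eta(x,t+1),\tag{3}$$

where $\mathcal S$ is any nonempty subset of $\{0,\pm e_1,\dots,\pm e_d\}$. This is the limit $\lambda/\nu\to\infty$ of the usual polymer discretization of Eq. (1), also called last-passage percolation. The variables $\eta$ are independent, with a common log-concave density $f$ of unit variance. We show that *there are universal constants $c,C>0$ such that, for every $d\ge1$, $L\ge8$, $t\ge1$ and every initial condition,*

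$$W(L,t)\ \ge\ (2d)^{-C}\,\min(t,L)^{c/d}.\tag{4}$$

Below, $c$ and $C$ denote positive numerical constants whose values may change from line to line.

As in Ref. [6], we compare fluctuations at successive scales. Here, however, the blocks are pieces of the optimal polymer, and the relations between scales are exact inequalities. Two general devices are borrowed from other settings: spreading a logarithmic entropy over scales, as for random walks on graphs of polynomial growth [14], and localizing a log-concave measure by noisy observations [15]. We also use three standard facts.

(i) Marginals of log-concave functions are log-concave [16].

(ii) A log-concave density $\rho$ on the line, with mean $\bar x$ and standard deviation $\sigma$, satisfies $1/(8\sigma)\le\rho(\bar x)\le\sup\rho\le1/\sigma$. In the plane, a centered log-concave density with identity covariance is at most $C$, and is at least $c$ on a fixed disc around the origin [17]. By log-concavity it is then at most $Ce^{-c|x|}$.

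(iii) The property $\rho(x\vee y)\rho(x\wedge y)\ge\rho(x)\rho(y)$, with coordinatewise maximum and minimum, passes to marginals [18]. It holds for products of log-concave functions of coordinate differences.

Iterating Eq. (3) backwards for $N$ steps and relabeling time expresses a height as

$$F=\max_\gamma\Big[\sum_{u=1}^N\eta(\gamma_u,u)+g(\gamma_N)\Big].\tag{5}$$

The paths lie in $\mathbb Z^d$, start at $\gamma_1=0$ and have steps in $\mathcal S$. The function $g$ is deterministic and arbitrary. It may take the value $-\infty$, provided $F$ is finite. From now on $\gamma$ is the almost surely unique optimal path. We write $w_u=\eta(\gamma_u,u)$ and $w(J)=\sum_{u\in J}w_u$.

Let $M$ be the median of $F$. We use $\mathbb P,\mathbb E$ for the original law, and $\mathbf P,\mathbf E$ for the law conditioned on $F>M$, an event of probability $1/2$. Conditional laws and variances refer to $\mathbf P$ unless stated otherwise.

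Let $\mathcal R$ consist of the path $\gamma$ and all the noise off it. A competing path differs from $\gamma$ by detours over disjoint time intervals, and each detour can be made separately. Given $\mathcal R$, the density of $w$ is therefore proportional to

$$\prod_u f(w_u)\prod_J\mathbf 1\{w(J)>b_J\}.\tag{6}$$

Here $J$ runs over intervals, and the threshold $b_J\in[-\infty,\infty)$ is determined by the best detour over $J$, hence by $\mathcal R$. The condition $F>M$ is included as the constraint for $J=[1,N]$. We call each constraint a *wall*, and $w(J)-b_J$ its *slack*. The density (6) is log-concave.

We now introduce the scales. Suppose $N\ge9$, and choose $n$ with $3^{n+1}\le N<3^{n+2}$. A block $B$ of level $k$ is an interval of $3^k$ times, and its successive thirds are $B^-,B^0,B^+$. Let $B_n=(a_n,a_n+3^n]$, with $a_n$ a uniform integer in $[3^n,2\cdot3^n)$. Let $B_{k-1}$ be a uniformly chosen third of $B_k$. These choices are independent of the noise, and $\langle\cdot\rangle$ denotes the average over them and over $\mathbf P$.

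Let $\mathcal F_B$ be the $\sigma$-field generated by $\mathcal R$ and the weights outside $B$. Let $\mathcal G_B$ contain in addition the weights in $B^0$. Define

$$\begin{aligned}
Z(B)&=\min_{J\supseteq B}\,[w(J)-b_J], & U(B)^2&=\operatorname{Var}(F\mid\mathcal F_B),\\
V(B)^2&=\operatorname{Var}(F\mid\mathcal G_B), & D(B)^2&=\min_{\zeta\in\mathbb R}\operatorname{Var}\big(w(B^-)-\zeta F\mid\mathcal G_B\big).
\end{aligned}\tag{7}$$

Thus $D$ measures how much weight the two outer thirds can exchange at fixed $F$. The quantities that we follow across scales are

$$G_k=\big\langle\ln Z(B_k)+\ln U(B_k)^2\big\rangle,\qquad y_k=\langle y(B_k)\rangle,\qquad y=\min(1,V/D).\tag{8}$$

Both terms of $G_k$ are nondecreasing in $k$. For $Z$ this holds pointwise. For $U$, take $\sigma$-fields $\mathcal A\subset\mathcal B$ and set $r=\operatorname{Var}(F|\mathcal B)/\operatorname{Var}(F|\mathcal A)$. Then $\mathbf Er\le1$, and

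$$\Delta(\mathcal A,\mathcal B):=-\mathbf E\ln r\ \ge\ \mathbf E(1-r)+\tfrac12\mathbf P(r\le\tfrac14).\tag{9}$$

So $\Delta$ is nonnegative, and it is additive along increasing $\sigma$-fields. The bounds (23) and (24) below show that all $G_k$ are finite.

Equation (9) already gives a first gain. Given $\mathcal G_B$, the squared correlation of $F$ with $w(B^-)$ is $\zeta^2V^2/(\zeta^2V^2+D^2)$, where $\zeta$ is the minimizer in (7). For $w(B^+)$ one replaces $\zeta$ by $1-\zeta$. One of the two is at least $y^2/5$, and revealing the corresponding third reduces the expected variance by at least this fraction. Hence

$$\langle y(B_k)^2\rangle\le15\,(G_k-G_{k-1}).\tag{10}$$

The last quantity measures information. For $1\le t\le T\le N$ and a path $\pi$ of length $t$, put

$$q_T(\pi)=\mathbb P(F>M,\ \gamma_{\le t}=\pi\mid\eta_{\le T}),\qquad X(t,T)=\ln q_T(\gamma_{\le t}).$$

For $B=(a,a+3\tau]$ let

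$$I_B=X(a+\tau,a+2\tau)-X(a-\tau,a),\qquad H_k=\langle|I_{B_k}|\rangle .$$

The proof rests on three inequalities, in which $j$ is a universal integer:

$$\sum_{k=1}^nH_k\le Cdn,\tag{11}$$

$$y_k+G_k-G_{k-1}\ge\frac{c}{1+H_k}\qquad(1\le k\le n),\tag{12}$$

$$2y_k\le y_{k-j}+C\,(G_k-G_{k-j-1})\qquad(j<k\le n).\tag{13}$$

The first says that the lattice allows only $O(d)$ units of information per scale. The second says that large exchanges at nearly fixed $F$ cost information. The third says that the exchanges grow with the scale unless $G_k$ increases. Together they force $G_k$ to increase by $c/d$ per scale on average.

We begin with the proof of Eq. (11). Given $\eta_{\le T}$, a path $\pi$ with $q_T(\pi)>0$ must be the optimal path to its own endpoint. There are at most $(2N+1)^d$ such paths, so $\mathbf Ee^{-X}\le2(2N+1)^d$. By Jensen's inequality,

$$0\le e(t,T):=-\mathbf EX(t,T)\le Cdn .$$

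Split $I_B=I'+I''$, where

$$I'=X(a+\tau,a+2\tau)-X(a-\tau,a+2\tau),\qquad I''=X(a-\tau,a+2\tau)-X(a-\tau,a).$$

Clearly $I'\le0$. Also $\mathbf Ee^{-I''}\le2\,\mathbb E\sum_\pi q_a(\pi)=1$, the sum being over paths of length $a-\tau$. This gives $\mathbf E|I''|\le\mathbf EI''+2$, and therefore

$$\mathbf E|I_B|\le e(a+\tau,a+2\tau)+e(a-\tau,a)-2e(a-\tau,a+2\tau)+2 .$$

Let $e_k$ be the average of $e(a-\tau,a)$ for $B=B_k$, and set $e_{n+1}=0$. A shift by $O(3^k)$ changes the law of $a_n$ by $O(3^{k-n})$ in total variation. Hence

$$H_k\le2(e_k-e_{k+1})+2+C\,3^{k-n}dn .$$

Summing over $k$ proves Eq. (11).

The other two inequalities need a monotonicity property of (6). Freeze any set of weights, keep any family of walls, and let $A$ be an interval of unfrozen times. *The laws of the weights in $A$ given $w(A)=s$ and given $w(A)=s+v$, with $v>0$, can be coupled so that the sum over every initial or final segment of $A$ increases by an amount in $[0,v]$.* Here and below, conditioning values lie in the interior of the support.

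To see this, use as coordinates the partial sums $\phi_u$ of the unfrozen weights, with an arbitrary origin. The density is a product of log-concave functions of differences $\phi_{u'}-\phi_u$. By (iii), the conditional law of one coordinate, given some of the others, is stochastically increasing in them. It also commutes with a common translation. In the two copies, pin the coordinates at the ends of $A$ to $(0,s)$ and to $(0,s+v)$. Sample the intermediate coordinates one at a time, using the same quantile in both copies. By induction $\phi_u\le\phi'_u\le\phi_u+v$, which is the claim.

We shall apply this when the unfrozen times form intervals $A_1,\dots,A_m$ separated by frozen gaps. Write $S_i=w(A_i)$. Call a wall *linking* if it meets at least two of the $A_i$, and let $Y$ be the least slack of a linking wall. Let $\mu$ be the law obtained by deleting the linking walls. Under $\mu$ the intervals are independent, and the true law is $\mu(\cdot\mid Y>0)$. Put $\theta_x(S)=\mu(Y>x\mid S)$. Applying the coupling in each interval gives

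$$\theta_x\text{ is nondecreasing in each }S_i,\qquad \theta_x(S)\le\theta_{x-\|S-S'\|_1}(S').\tag{14}$$

We also use this construction with $F$ frozen. In that case $\mu$ is conditioned on $\sum_iS_i$, and the walls containing all the $A_i$ are constant and are left out of $Y$. The inequality in (14) still holds, because the intervals remain independent given $S$.

We turn to the proof of Eq. (12). The first step is to show that a small ratio $V/D$ requires a nearby wall. Condition on $\mathcal G_B$, so that $A_1=B^-$ and $A_2=B^+$. Every linking wall contains $B^0$, so $Y\ge Z(B^0)$. The density $\rho$ of $S_1$ is unimodal and, by (ii), at most $1/D$.

Let $\rho(s'|s)$ be the density of $S_2$ given $S_1=s$. It equals the $\mu$-density of $S_2$ times $\theta_0(s,s')$, divided by a normalization that is nondecreasing in $s$. Whenever $\rho(s)\rho(s-v)>0$, Eq. (14) thus gives

$$\rho(s'|s)\,\mathbf P(Y>v\mid s,s')\le\rho(s'|s-v).$$

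Let $\bar F$ be the conditional mean of $F$. Integrating, we find

$$\mathbf P(Y>v,\ F\le\bar F+v/2\mid\mathcal G_B)\le\int[\rho(s)-\rho(s-v)]_+\,ds+\mathbf P(F\le\bar F-v/2\mid\mathcal G_B).$$

The integral is at most $v/D$ by unimodality. Chebyshev's inequality then yields

$$\mathbf P\big(Z(B^0)>v\mid\mathcal G_B\big)\le\frac vD+\frac{4V^2}{v^2}.\tag{15}$$

We may assume $y_k+G_k-G_{k-1}\le1/100$, since otherwise Eq. (12) is immediate. Take $B=B_k$. By Eq. (15), the event $Z(B^0)>8V$ has probability at most $8y_k+1/16$. The event $Z(B)>2Z(B^0)$ has probability at most $3(G_k-G_{k-1})/\ln2$. So $Z(B^-)\le Z(B)\le16V$ with probability at least $1/2$.

Now set $t=a+\tau$ and $T=a+2\tau$, and let $\Phi$ be the conditional distribution function of $Z(B^-)$ given $\gamma_{\le t}$ and $\eta_{\le T}$. The event $\Phi(Z(B^-))\le1/4$ has probability at most $1/4$. Consequently

$$\langle\Phi(16V)\rangle\ge1/16.\tag{16}$$

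The second step is to show that a nearby wall makes $I_B$ vary. Given $\mathcal G_B$, the term $X(a-\tau,a)$ is constant, while $X(t,T)$ depends only on the weights in $B^-$. Let $w^-$ and $w$ be coupled samples of these weights under the true law, with sums $s-v$ and $s$.

Put $\pi=\gamma_{\le t}$. For any realization of the noise after $T$, extend $\pi$ by its optimal continuation, which does not depend on the weights on $\pi$. The event defining $q_T(\pi)$ says that this extended path satisfies all its walls. The walls ending before $t$ hold for both $w^-$ and $w$, and those starting after $t$ do not involve these weights. In passing from $w^-$ to $w$, no wall containing $t$ loses slack, and those containing $B^-$ gain exactly $v$. Hence

$$q_T(\pi)\big|_{w^-}\le[1-\Phi(v)]\;q_T(\pi)\big|_{w},$$

with $\Phi$ evaluated at $w$. It follows that $x(s)=\mathbf E[I_B\mid\mathcal G_B,S_1=s]$ is nondecreasing, and that

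$$x(s)-x(s-v)\ge\mathbf E[\Phi(v)\mid\mathcal G_B,S_1=s].\tag{17}$$

For $R>0$, let $\Lambda$ be the interval on which $|x|\le R$. The conditional probability that $S_1\notin\Lambda$ is at most $\mathbf E[|I_B|\mid\mathcal G_B]/R$. The conditional probability that $S_1\in\Lambda$ but $S_1-v\notin\Lambda$ is at most $v/D$. Over the remaining values of $s$, the integral of $x(s)-x(s-v)$ telescopes to at most $2Rv$. Since $\rho\le1/D$ and $\Phi\le1$,

$$\mathbf E[\Phi(v)\mid\mathcal G_B]\le\frac{\mathbf E[|I_B|\mid\mathcal G_B]}R+(2R+1)\min(1,v/D).$$

Take $v=16V$, which is $\mathcal G_B$-measurable, and average. With Eq. (16) we obtain

$$\frac1{16}\le\frac{H_k}R+16(2R+1)\,y_k .$$

The choice $R=32(1+H_k)$ proves Eq. (12).

For the proof of Eq. (13) we need an elementary estimate. *Let independent, compactly supported, log-concave variables be conditioned on their sum and divided into two groups. If each group contains at least $p/2$ variables of conditional variance at least $\sigma_0^2$, then the conditional density of the sum over either group is at most*

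$$C/(\sigma_0\sqrt p).\tag{18}$$

Indeed, a common exponential tilt makes the prescribed sum equal to its mean, without changing the conditional law. Let $\sigma_i^2$ be the tilted variances and $\sigma^2$ their sum. By (ii), the density of the total at its mean is at least $1/(8\sigma)$. If $\sigma_i^2\le\sigma^2/2$, conditioning therefore multiplies the density of the $i$th variable by at most $8\sqrt2<12$, so its conditional variance is at most $12\sigma_i^2$. If $\sigma_i^2>\sigma^2/2$, the same conclusion follows by applying this argument to the sum of the other variables. The two group sums thus have tilted standard deviations $\sigma_\pm\ge c\sigma_0\sqrt p$. Their conditional densities are at most $8\sigma/(\sigma_-\sigma_+)$, which gives (18).

Let $B$ have level $k>j\ge2$, and put $p=3^{j-2}$. Each of $B^-$ and $B^+$ has $p$ descendants of level $k-j+1$. We *mark* their middle thirds. The $2p$ marked blocks form a fraction $2/9$ of the level-$(k-j)$ descendants of $B$.

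Take as the intervals $A_i$ the $m=4p$ outer thirds of the marked blocks. Let $\mathcal H$ be generated by $\mathcal R$, the weights outside these intervals, and $F$. For each marked $B'$ we have $\mathcal G_B\subset\mathcal G_{B'}$ and $\mathcal G_B\subset\mathcal H\subset\mathcal G_{B'}\vee\sigma(F)$. With $\mu$ and $Y$ defined given $\mathcal H$, set

$$\ell=\frac{K\,D(B)}{\sqrt p},\qquad\Theta(x)=\mu(Y>x),\qquad\mathcal T=\{\Theta(-m\ell)>2\Theta(0)\}.$$

Let $P_1=\mathbf P(\mathcal T\mid\mathcal G_B)$, and let $P_2$ be the average over marked blocks of $\mathbf P(D(B')<\ell\mid\mathcal G_B)$. We claim that there are numerical constants $\varepsilon$ and $K$, *independent of $p$*, for which

$$P_1+P_2\ge\varepsilon.\tag{19}$$

To prove the claim, condition on $\mathcal G_B$ and suppose that $P_1+P_2<\varepsilon\le1/10$. Observe each $S_i$ with an independent error, uniform in $[-\ell/2,\ell/2]$. The observations $\xi$ confine $S$ to a cube $Q$ of side $\ell$. We call the law of $S$ given $(\mathcal H,\xi)$ the posterior.

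By Eq. (14), $\theta_0(S)\le\theta_{-m\ell}(S')$ for $S,S'\in Q$. The posterior is therefore bounded, as a measure, by

$$\kappa\;\mu(\cdot\mid Q),\qquad\kappa=\frac{\mu(\theta_{-m\ell}\mathbf 1_Q)}{\mu(\theta_0\mathbf 1_Q)}.\tag{20}$$

The density of $\xi$ given $\mathcal H$ is $\ell^{-m}\mu(\theta_0\mathbf 1_Q)/\Theta(0)$. Hence $\mathbf E[\kappa\mid\mathcal H]\le\Theta(-m\ell)/\Theta(0)$, which is at most 2 outside $\mathcal T$. So $\kappa\le20$ with probability at least $8/10$.

Next, let $S_i$ be the weight of the first third of a marked block $B'$, and let $\rho$ now be its density given $\mathcal G_{B'}$ and $F$. The planar bound in (ii), applied to the standardized pair $(S_i-\zeta F,F)$, gives

$$\mathbf E[\sup\rho\mid\mathcal G_{B'}]\le C/D(B').$$

Given $\mathcal G_{B'}$ and $F$, only $\xi_i$ and $\xi_{i+1}$ carry information on $S_i$. For fixed $\xi_i$, the variable $\xi_{i+1}$ ranges over a length at most $2\ell$. After conditioning also on $\xi$, the expected supremum of the density of $S_i$ is thus at most

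$$\frac2\ell\int\sup_{|s-\xi_i|\le\ell/2}\rho(s)\,d\xi_i=\frac2\ell+2\sup\rho .$$

When $D(B')\ge\ell$, it follows that $S_i$ lies within $2\delta\ell$ of its posterior mean with probability at most $C\delta$. When its posterior standard deviation is below $\delta\ell$, on the other hand, it does so with probability at least $3/4$. The expected fraction of marked blocks with such a small posterior deviation is therefore at most $\frac43(P_2+C\delta)$. Fix $\varepsilon$ and $\delta$ so that this is below $1/40$.

By Markov's inequality, with probability at least $7/10$ we have $\kappa\le20$, and each of $B^\pm$ contains at least $p/2$ variables $S_i$ of posterior variance at least $\delta^2\ell^2$. By (20), these variables have variance at least $\delta^2\ell^2/20$ under $\mu(\cdot\mid Q)$. That measure is a product of compactly supported log-concave laws conditioned on the sum, so (18) applies to it. Using (20) again, the posterior density of $w(B^-)$ is at most $C/(\delta\ell\sqrt p)$. Hence

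$$\mathbf E\big[\operatorname{Var}(w(B^-)\mid\mathcal H,\xi)\,\big|\,\mathcal G_B\big]\ge c\,\delta^2K^2D(B)^2 .$$

Since $F$ is $\mathcal H$-measurable, the left side is at most $D(B)^2$. For a large numerical $K$ this is a contradiction, and Eq. (19) is proved.

We now fix $j$ so that $\varepsilon\sqrt p\ge72K$, and treat the two alternatives in Eq. (19). Suppose first that $P_1\ge\varepsilon/2$. The function $Y$ is concave in $w$, so $\Theta$ is log-concave by (i). On $\mathcal T$ this implies

$$\mathbf P(Y>x\mid\mathcal H)\le2^{-x/(m\ell)}\qquad(x\ge0).$$

Given $\mathcal G_B$, the slack $Z(B)$ is $F$ minus a constant. It is thus $\mathcal H$-measurable, and by (ii) it exceeds $\varepsilon V(B)/4$ except with probability at most $\varepsilon/4$. Therefore $\mathbf P(Y\le Z(B)/2\mid\mathcal G_B)\ge c\,y(B)$. Every linking wall contains a descendant of $B$ of level $k-j-1$. If $\mathcal D_1$ is the event that some such descendant has $Z\le Z(B)/2$, we conclude that $\mathbf P(\mathcal D_1\mid\mathcal G_B)\ge c\,y(B)$.

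Suppose instead that $P_2\ge\varepsilon/2$. Let $\mathcal D_2$ be the event that some marked block has $V\le V(B)/2$. If $\mathbf P(\mathcal D_2\mid\mathcal G_B)\le\varepsilon/18$, then with probability at least $\varepsilon/18$ a uniform level-$(k-j)$ descendant $B'$ has both $D(B')<\ell$ and $V(B')>V(B)/2$. In that event

$$y(B')\ge\min\Big(1,\frac{\sqrt p}{2K}\,y(B)\Big).$$

So the conditional mean of $y(B')$ is at least $2y(B)$, unless $y(B)>2K/\sqrt p$, in which case $y(B)\le Cy(B)^2$.

In all cases we have shown that

$$2y(B)\le\mathbf E[y(B')\mid\mathcal G_B]+C\big[\mathbf P(\mathcal D_1\mid\mathcal G_B)+\mathbf P(\mathcal D_2\mid\mathcal G_B)+y(B)^2\big],\tag{21}$$

where the first term includes the average over $B'$. For $B=B_k$, each term in the bracket has average at most $C(G_k-G_{k-j-1})$. For $\mathcal D_1$ this follows from the pointwise monotonicity of $Z$. For $\mathcal D_2$ it follows from Eq. (9), since $\Delta(\mathcal G_B,\mathcal G_{B'})\le\Delta(\mathcal F_B,\mathcal F_{(B')^-})$ for marked $B'$. For $y^2$ it is Eq. (10). This proves Eq. (13).

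We can now combine the three inequalities. Summing Eq. (13) gives $\sum_{k=1}^ny_k\le2j+C(G_n-G_0)$. Equations (11) and (12), with the Cauchy-Schwarz inequality, give

$$\sum_{k=1}^ny_k+G_n-G_0\ge\frac{c\,n^2}{n+\sum_kH_k}\ge\frac{cn}d .$$

Hence

$$G_n-G_0\ge cn/d-C.\tag{22}$$

It remains to bound the two end values. A positive variable with density at most $1/b$ has mean logarithm at least $\ln b-1$. Given $\mathcal F_B$, the slack $Z(B)$ has density at most $1/U(B)$, so $\mathbf E\ln U\le\mathbf E\ln Z+1$. The wall $J=[1,N]$ ensures $Z\le F-M$. Thus

$$G_n\le3\,\mathbf E\ln(F-M)+2.\tag{23}$$

At the smallest scale, $B_0=\{u\}$. Given $\mathcal F_{B_0}$, the law of $w_u$ is $f$ conditioned on a half-line of mass $p_u\ge\int_{w_u}^\infty f$. Its density is at most $1/p_u$, so $G_0\ge3\langle\ln p_u\rangle-C$.

Under $\mathbb P$, the variables $-\ln\int_{\eta(x,u)}^\infty f$ are independent standard exponentials. There are at most $(2d+1)^N$ paths. The exponential moment of order $1/2$ shows that the largest sum of these variables along a path has mean at most $2N\ln(4d+2)$. Passing to $\mathbf P$ costs a factor 2, and $u$ takes each value with probability at most $9/N$. Therefore

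$$G_0\ge-C\ln(2d).\tag{24}$$

Equations (22)–(24) give the central estimate of this Letter: *for every $d$, every $N$ and every boundary function $g$,*

$$\mathbb E\big[\ln(F-M)\,\big|\,F>M\big]\ \ge\ \frac cd\ln N-C\ln(2d).\tag{25}$$

For $N<9$, the single-site estimate with $u=1$ suffices. By Jensen's inequality, and because the median minimizes the mean absolute deviation,

$$\sqrt{\operatorname{Var}_{\mathbb P}F}\ \ge\ \mathbb E|F-M|\ \ge\ (2d)^{-C}N^{c/d}.\tag{26}$$

This covers flat growth, where $g=0$, as well as the point-to-point polymer.

To obtain the roughness, take $N=\min(t,\lfloor L/8\rfloor)$ and condition on the surface at time $t-N$. The backward cones do not wrap around the substrate, so each $h(x,t)$ has the form (5) and obeys Eq. (26). If the first coordinates of $x$ and $x'$ are more than $2N$ apart, the cones are disjoint and the two heights are conditionally independent. At least $3/8$ of all pairs have this property. Since

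$$W^2=\frac1{2L^{2d}}\sum_{x,x'}\mathbb E\,[h(x,t)-h(x',t)]^2,$$

Eq. (4) follows. The initial condition was arbitrary, so the bound also holds in any stationary state. Thus *$\alpha\ge c/d$ and $\beta\ge c/d$ in every dimension*. The exponents may be read as lower limits, so their existence need not be assumed.

We close with the scope of the result. Equations (12) and (13) do not involve the dimension. Apart from the prefactor, $d$ enters only through Eq. (11), which uses the fact that a path has polynomially many possible endpoints. On a tree that number is exponential and the argument gives no growth, in agreement with Ref. [3].

The constant $c$ produced by the proof is small, and we have not optimized it. We therefore establish the $1/d$ form of the lower bounds proposed in Refs. [6,8], but not their numerical coefficients, and we give no matching upper bound. Log-concavity cannot simply be dropped: if the noise has an atom at its maximum value whose sites percolate, the fluctuations can remain bounded. Finally, the theorem concerns Eq. (3). At weak coupling and $d\ge3$ there is a smooth phase [19], and carrying the bound over to the rough phase at finite coupling relies on universality, which we have not proved.

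In conclusion, KPZ growth at infinite coupling with log-concave noise is rough, with a positive power law, in every finite dimension. The $1/d$ lower bound predicted by real-space renormalization [6] holds for the microscopic dynamics itself, and this dynamics has no upper critical dimension, at $d=4$ or elsewhere.

---

[1] M. Kardar, G. Parisi and Y.-C. Zhang, Phys. Rev. Lett. **56**, 889 (1986).

[2] T. Halpin-Healy and Y.-C. Zhang, Phys. Rep. **254**, 215 (1995).

[3] B. Derrida and H. Spohn, J. Stat. Phys. **51**, 817 (1988).

[4] M. Lässig and H. Kinzelbach, Phys. Rev. Lett. **78**, 903 (1997); F. Colaiori and M. A. Moore, Phys. Rev. Lett. **86**, 3946 (2001).

[5] S. G. Alves, T. J. Oliveira and S. C. Ferreira, Phys. Rev. E **90**, 020103 (2014); T. J. Oliveira, Phys. Rev. E **106**, L062103 (2022).

[6] C. Castellano, A. Gabrielli, M. Marsili, M. A. Muñoz and L. Pietronero, arXiv:cond-mat/9809197. See also C. Castellano, M. Marsili, M. A. Muñoz and L. Pietronero, arXiv:cond-mat/9904434.

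[7] C. Castellano, M. Marsili and L. Pietronero, Phys. Rev. Lett. **80**, 3527 (1998).

[8] L. C. Lapas, M. S. Gomes-Filho and F. A. Oliveira, arXiv:2611.26166.

[9] K. Johansson, Commun. Math. Phys. **209**, 437 (2000).

[10] C. M. Newman and M. S. T. Piza, Ann. Probab. **23**, 977 (1995); E. Bates and S. Chatterjee, arXiv:1810.03656; M. Damron, J. Hanson, C. Houdré and C. Xu, Ann. Inst. H. Poincaré Probab. Stat. **56**, 1336 (2020).

[11] S. Nakajima, Electron. Commun. Probab. **24**, no. 65 (2019).

[12] S. Armstrong and A. Bou-Rabee, arXiv:2610.42124, extending the planar result of R. Basu, V. Sidoravicius and A. Sly, arXiv:2604.01214.

[13] S. Chatterjee, arXiv:1706.04290, Sec. 3.

[14] I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Ann. Probab. **43**, 2332 (2015).

[15] R. Eldan, Geom. Funct. Anal. **23**, 532 (2013).

[16] A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973).

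[17] L. Lovász and S. Vempala, Random Struct. Algorithms **30**, 307 (2007), Sec. 5.

[18] S. Karlin and Y. Rinott, J. Multivariate Anal. **10**, 467 (1980).

[19] J. Z. Imbrie and T. Spencer, J. Stat. Phys. **52**, 609 (1988).
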